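# Jones–Wolff theory for simple random walk on arbitrary planar sets via subharmonic functions and the curvature of level lines

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a discrete Jones–Wolff theorem. For every set $A\subset\mathbb Z^2$ of diameter at most $n$, connected or not, the harmonic measure $\omega$ of simple random walk satisfies
$$
\sum_{x\in A}\omega(x)^{1-\delta}\le C\,n^{\delta+C\delta^2},\qquad 0<\delta<1,
$$
where $C$ is an absolute constant. Hence all but $\varepsilon$ of the mass lies on $n\exp\big(C\sqrt{\log n\,\log(2/\varepsilon)}\big)$ points. We also show that the entropy of $\omega$ is at most $\log n+C$. The proofs rest on a lower bound for the gradient of an arbitrary logarithmic potential, obtained from the total curvature of its level lines. We give applications to the size of the support and to walks with an arbitrary starting point.

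## 1. Introduction

The size of the set on which harmonic measure lives is a classical subject of potential theory. In the plane, the answer for Brownian motion is known for every domain: harmonic measure is carried by a set of dimension at most one. For random walks, the corresponding answer has been known for connected sets.

In this paper, we treat arbitrary finite sets $A\subset\mathbb Z^2$. Let $(X_t)$ be simple random walk and let $\tau_A$ be its hitting time of $A$. The hitting distribution and the harmonic measure from infinity are
$$
H_A(z,x):=\mathbb P_z(X_{\tau_A}=x),\qquad \omega_A(x):=\lim_{|z|\to\infty}H_A(z,x).
$$
A set of diameter $n$ can have order $n^2$ points of positive harmonic measure. The question is whether $n^{1+o(1)}$ of them always carry almost all of the mass. We answer it affirmatively, with Gaussian tails.

### 1.1. Historical remarks and aims of this paper

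**Remark on results in the continuum.** Makarov [15] proved that harmonic measure of a simply connected planar domain has dimension one. For arbitrary planar domains, Jones and Wolff [10] proved that the dimension is at most one, and Wolff [17] found a carrier of $\sigma$-finite length. An exposition of [10] is given in [6]. In $\mathbb R^d$, Bourgain [4] proved that the dimension is less than $d$; see [1] for recent progress.

The theorems of [10, 17] use coverings by discs of different sizes, whereas the lattice question concerns one prescribed scale. This difference is essential. Guillén-Mola [9] constructed a planar harmonic measure of packing dimension two. For that measure, the literal analogue of our moment estimate, with lattice points replaced by squares of a fixed size, is false.

**Remark on results for random walks.** The closest earlier work is Lawler's discrete version of Makarov's theorem.

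**Theorem** ([13]). *Let $1/2<\alpha<1$ and $0<\beta<\alpha-1/2$. There is $C=C(\alpha,\beta)$ such that every connected set $A\subset\mathbb Z^2$ of radius $n$ satisfies*
$$
\omega_A\Big(\big\{x:\ n^{-1}e^{-(\log n)^\alpha}\le\omega_A(x)\le n^{-1}e^{(\log n)^\alpha}\big\}\Big)\ge1-C(\log n)^{-\beta}.
$$

Sets without a connectivity assumption were studied by Benjamini [2] and by Bolthausen and Münch-Berndl [3]. The latter adapted Bourgain's method to $\mathbb Z^d$ and obtained bounds of the form $n^\rho$ with an exponent $\rho<d$. To our knowledge, the exponent one has not been reached for general subsets of $\mathbb Z^2$.

**Remark on the method of this paper.** Carleson [5] and Jones and Wolff [10] use an identity for $\int\log|\nabla G|\,d\omega$, where $G$ is the Green function. Theorem 2.1 below is a version for the potential of any smooth nonnegative density. Its proof integrates the curvature of level lines. This device is familiar in geometry (see, *e.g.*, [16]), and the curvature of level sets also appears in the study of harmonic measure in [1].

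In [10, 17] the domain is modified to keep the gradient bounded. Since Theorem 2.1 has no boundary condition, we can smooth the measure instead. The resulting local estimate loses a constant factor, so it cannot simply be iterated from scale to scale. We sum it over record scales, which are analogous to the ladder epochs of fluctuation theory [7, Chapter XII].

**Objective of this paper.** We aim to remove connectivity from the lower bound for $\omega_A(x)$ in Lawler's theorem, and to replace $(\log n)^\alpha$ by a multiple of $\sqrt{\log n}$. The upper bound in that theorem cannot extend to all sets, as a two-point set shows. None of the dimension theorems above is used in our proofs.

### 1.2. Summary of the main result

Throughout, $A\subset\mathbb Z^2$ is finite and nonempty, $n\ge2$, and $\operatorname{diam}A\le n$. We write $\omega=\omega_A$.

**Theorem 1.1** (Moment estimate). *There is an absolute constant $C_0\ge1$ such that for every $\delta\in(0,1)$,*
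$$
\sum_{x\in A}\omega(x)^{1-\delta}\le C_0\,n^{\delta+C_0\delta^2}.\tag{1.1}
$$

The next result involves the discrete Robin constant $\gamma(A)$, defined in (3.2).

**Theorem 1.2** (Entropy estimate). *There is an absolute constant $C$ such that*
$$
\sum_{x\in A}\omega(x)\log\frac1{\omega(x)}\le 2\pi\gamma(A)+C\le\log n+2C .
$$

**Remark 1.3.** A straight segment shows that the term $\delta$ in the exponent of (1.1), and the term $\log n$ in Theorem 1.2, cannot be lowered. Makarov's examples in the continuum suggest that the term of order $\delta^2$ is also necessary, but we do not prove this on the lattice.

### 1.3. Summary of applications

Theorem 1.1 has the following consequences, with absolute constants $c,C>0$.

1. (Corollary 5.1) For $0\le\lambda\le\log n$, the points with $\omega(x)<e^{-\lambda}/n$ have total mass at most $Ce^{-c\lambda^2/\log n}$. All but $\varepsilon$ of the mass lies on $n\exp\big(C\sqrt{\log n\,\log(2/\varepsilon)}\big)$ points.
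2. (Corollary 5.2) For $1\le\beta\le2$, at most $Cn^{\beta-c(\beta-1)^2}$ points satisfy $\omega(x)\ge n^{-\beta}$.
3. (Corollary 6.2) For every starting point $z$, the measure $H_A(z,\cdot)$ is carried by $n^{1+\varepsilon}$ points, up to mass $C\varepsilon^{-1}n^{-c\varepsilon^2}$.

### 1.4. Plan for the paper and notation

Section 2 proves the inequality for logarithmic potentials. Section 3 bounds the field generated by $\omega$ near points of $A$. Theorems 1.1 and 1.2 are proved in Section 4, and Sections 5 and 6 contain the applications.

**Notation.**

- We identify $\mathbb R^2$ with $\mathbb C$. The closed disc with center $x$ and radius $r$ is $B(x,r)$.
- The letter $C$ stands for an absolute constant that may change from line to line. We write $a\lesssim b$ for $a\le Cb$, and $a\simeq b$ for $a\lesssim b\lesssim a$. All $O(\cdot)$ terms have absolute constants.
- We put $\log_+t:=\max(\log t,0)$. Sums involving $1/\omega(x)$ run over the points with $\omega(x)>0$.
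- The *potential* of $f\in C_c^\infty(\mathbb R^2)$ is $\frac1{2\pi}\log|\cdot|*f$.
- We fix a radial function $\varphi\in C_c^\infty(\mathbb R^2)$, supported in $B(0,1/2)$, with $\varphi\ge0$ and $\int\varphi=1$.

## 2. Key estimates for logarithmic potentials

The purpose of this section is to show that the gradient of a potential cannot be very small on much of its own mass.

**Theorem 2.1.** *Let $f\in C_c^\infty(\mathbb R^2)$ satisfy $f\ge0$ and $m:=\int f\,dx>0$, and let $v$ be its potential. Then*
$$
\int f\log|\nabla v|\,dx\ \ge\ m\log\frac m{2\pi}-m-2\pi\min v .\tag{2.1}
$$

We first record the form in which this theorem is mainly used.

**Corollary 2.2.** *Suppose in addition that $f$ is supported in a disc of radius $R$ and that $|\nabla v|\le\Theta$. Then for every $\Lambda>0$,*
$$
\int_{\{|\nabla v|\le\Theta e^{-\Lambda}\}}f\,dx\le\frac{2\pi\Theta R}{\Lambda}.
$$

*Proof of Corollary 2.2.* At the center of the disc we have $v\le\frac m{2\pi}\log R$. Hence (2.1) gives
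$$
\int f\log\frac\Theta{|\nabla v|}\,dx\le m\log\frac{2\pi e\,\Theta R}{m}\le2\pi\Theta R,
$$
where we used $\log(et)\le t$. The integrand is nonnegative, and it is at least $\Lambda f$ on the set in question. ∎

*Proof of Theorem 2.1.* The function $v$ is smooth and subharmonic, with $\Delta v=f$. As $|x|\to\infty$,
$$
v(x)=\frac m{2\pi}\log|x|+o(1),\qquad|\nabla v(x)|=\frac{m+o(1)}{2\pi|x|}.\tag{2.2}
$$
Where $\nabla v\ne0$, put $\nu=\nabla v/|\nabla v|$ and $\kappa=\operatorname{div}\nu$. Then
$$
\kappa|\nabla v|=f-D^2v(\nu,\nu).\tag{2.3}
$$
We set both $\kappa$ and $D^2v(\nu,\nu)$ equal to zero on $\{\nabla v=0\}$. Since $D^2v=0$ almost everywhere on that set, (2.3) holds almost everywhere. In particular, $\kappa|\nabla v|$ is locally bounded.

**Step 1.** Let $t>\min v$ be a regular value of $v$. The set $\{v=t\}$ is a nonempty finite union of smooth Jordan curves. By the maximum principle, $v\le t$ inside each of them, so $\nu$ is the outward normal of each curve. By the theorem of turning tangents, each curve has total curvature $2\pi$. Therefore $\int_{\{v=t\}}\kappa\,ds\ge2\pi$.

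Sard's theorem and the coarea formula now yield, for $T>\min v$,
$$
\int_{\{v<T\}}\kappa|\nabla v|\,dx\ge2\pi(T-\min v).\tag{2.4}
$$

**Step 2.** Let $T$ be a regular value so large that $\operatorname{supp}f\subset\{v<T\}$. For $\epsilon>0$, put $g_\epsilon=(|\nabla v|^2+\epsilon^2)^{1/2}$. Then
$$
\operatorname{div}\big(\nabla v\,\log g_\epsilon\big)=f\log g_\epsilon+\frac{D^2v(\nabla v,\nabla v)}{g_\epsilon^2}.
$$
Integrate over $\{v<T\}$ and let $\epsilon\searrow0$. The first term on the right converges monotonically, and the second converges boundedly to $D^2v(\nu,\nu)$. Using (2.3), we obtain
$$
\int f\log|\nabla v|\,dx+m=\int_{\{v=T\}}|\nabla v|\log|\nabla v|\,ds+\int_{\{v<T\}}\kappa|\nabla v|\,dx .\tag{2.5}
$$

We have $\int_{\{v=T\}}|\nabla v|\,ds=m$. By (2.2), uniformly on $\{v=T\}$ as $T\to\infty$,
$$
\log|\nabla v|=\log\frac m{2\pi}-\frac{2\pi T}m+o(1).
$$
Thus the boundary term in (2.5) equals $m\log\frac m{2\pi}-2\pi T+o(1)$. Adding (2.4) and letting $T\to\infty$ proves (2.1). ∎

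## 3. Local estimates for the lattice potential

We use two standard facts about simple random walk. Let $\mathfrak a$ be its potential kernel, normalized by $\mathfrak a(0)=0$ and $\sum_{y\sim x}(\mathfrak a(y)-\mathfrak a(x))=1_{\{x=0\}}$. This is one quarter of the usual kernel.

First, by [8, 11], there are a constant $c_*$ and a smooth function $q$ on $\mathbb R^2\setminus\{0\}$, homogeneous of degree $-2$, such that
$$
\mathfrak a(z)=\frac1{2\pi}\log|z|+c_*+q(z)+O(|z|^{-3}),\qquad z\in\mathbb Z^2\setminus\{0\}.\tag{3.1}
$$

Second (see [14, Section 6.6]), there is a constant $\gamma(A)$ such that
$$
u(y):=\sum_{a\in A}\omega(a)\,\mathfrak a(y-a)-\gamma(A)\quad\text{satisfies}\quad u=0\ \text{on }A,\qquad u\ge0\ \text{on }\mathbb Z^2 .\tag{3.2}
$$
These two facts imply $2\pi\gamma(A)\le\log n+C$.

### 3.1. Local mass and local potential

For an integer $k\ge0$ and $x\in\mathbb Z^2$, we denote
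$$
M_k(x):=\sum_{a\in A}\omega(a)\Big(1+\frac{|x-a|}{2^k}\Big)^{-3},\qquad U_k(x):=\sum_{j=0}^kM_j(x),
$$
$$
L_k(x):=\sum_{a\in A}\omega(a)\log_+\frac{2^k}{1+|x-a|}.
$$
Thus $M_k(x)$ measures the mass near $x$ at scale $2^k$, and $U_k(x)$ accumulates these masses over all smaller scales.

**Lemma 3.1.**

1. $M_k\le M_{k+1}\le8M_k$ *and* $U_k\le U_{k+1}\le9U_k$.
2. $U_k\simeq M_k+L_k$.
3. $\sum_{x\in\mathbb Z^2}M_0(x)\le C$.

*Proof.* (1) and (3) are immediate from the definitions. For (2), it suffices to check that for $d\ge0$,
$$
\sum_{j=0}^k\Big(1+\frac d{2^j}\Big)^{-3}\simeq\Big(1+\frac d{2^k}\Big)^{-3}+\log_+\frac{2^k}{1+d}.
$$
If $d\ge2^k$, the sum is comparable to its last term. If $d<2^k$, the terms with $2^j\ge d$ lie in $[1/8,1]$, and their number is comparable to $1+\log_+\frac{2^k}{1+d}$. The remaining terms have a bounded sum. ∎

### 3.2. The field of the distant mass

The following lemma is where the vanishing and the nonnegativity in (3.2) enter the proof of Theorem 1.1.

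**Lemma 3.2.** *Let $x\in A$, $k\ge0$, and $r=2^k$.*

1. *The function*
$$
h(y):=\frac1{2\pi}\sum_{a\in A,\ |a-x|>16r}\omega(a)\log|y-a|
$$
*satisfies $|\nabla h|\lesssim U_k(x)/r$ on $B(x,4r)$.*

2. *For every $x'\in A$,*
$$
U_k(x')\lesssim\Big(1+\frac{|x-x'|}r\Big)^4U_k(x).
$$

*Proof.* Let $P$ be the Taylor polynomial of degree two of $h-h(x)$ at $x$. Since $h$ is harmonic near $x$, we have $P(x+z)=\operatorname{Re}(\alpha z+\beta z^2)$ for some $\alpha,\beta\in\mathbb C$. On $B(x,4r)$ we have $|D^3h|\lesssim M_k(x)/r^3$, and hence
$$
|h-h(x)-P|+r|\nabla h-\nabla P|\lesssim M_k(x)\quad\text{on }B(x,4r).\tag{3.3}
$$

**Step 1.** We claim that for $y\in\mathbb Z^2\cap B(x,4r)$,
$$
u(y)=P(y)+\frac{L_k(x)-L_k(y)}{2\pi}+O\big(M_k(x)\big).\tag{3.4}
$$
Since $u(x)=0$, we have $u(y)=\sum_a\omega(a)\big(\mathfrak a(y-a)-\mathfrak a(x-a)\big)$.

If $|a-x|>16r$, then (3.1) gives
$$
\mathfrak a(y-a)-\mathfrak a(x-a)=\frac1{2\pi}\log\frac{|y-a|}{|x-a|}+O\Big(\frac r{|x-a|^3}\Big).
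$$
By (3.3), these points contribute $P(y)+O(M_k(x))$.

If $|a-x|\le16r$, then $1+|y-a|\le21r$, and so
$$
2\pi\,\mathfrak a(y-a)=\log r-\log_+\frac r{1+|y-a|}+O(1).
$$
The same formula holds with $x$ in place of $y$. These points have total mass $O(M_k(x))$, and they include every point that contributes to $L_k(x)$ or $L_k(y)$. This proves (3.4).

**Step 2.** Since $u\ge0$ and $L_k\ge0$, (3.4) and Lemma 3.1.(2) imply that $P(y)\ge-CU_k(x)$ at the eight lattice points
$$
y=x+r\zeta,\qquad\zeta\in\{\pm1,\ \pm i,\ \pm1\pm i\}.
$$
Because $\sum\zeta=\sum\zeta^2=0$, the values of $P$ at these points add up to zero. Each value is therefore $O(U_k(x))$. These values determine $r\alpha$ and $r^2\beta$ linearly, so
$$
r|\alpha|+r^2|\beta|\lesssim U_k(x).\tag{3.5}
$$
Together with (3.3), this proves (1).

**Step 3.** Suppose first that $|x'-x|\le r$. Take $y=x'$ in (3.4), and use $u(x')=0$ and (3.5), to get $L_k(x')\lesssim U_k(x)$. Since also $M_k(x')\le8M_k(x)$, we obtain $U_k(x')\lesssim U_k(x)$.

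In general, let $l\ge0$ be the least integer with $|x'-x|\le2^lr$. By the case just proved and Lemma 3.1.(1),
$$
U_k(x')\le U_{k+l}(x')\lesssim U_{k+l}(x)\le9^lU_k(x).
$$
This proves (2). ∎

## 4. Moment and entropy estimates

We now combine Sections 2 and 3. The central quantity is $U_k(x)/2^k$, which plays the role of the gradient of $u$ at scale $2^k$.

### 4.1. Points at which the gradient decreases

The next proposition bounds the mass of the points at which this quantity falls by a factor $e^\Lambda$, on passing to smaller scales, without first exceeding its initial bound.

**Proposition 4.1.** *Let $0\le j\le k$ be integers and let $\theta,\Lambda>0$. Suppose that $E\subset A$ has diameter at most $2^k$, and that every $x\in E$ satisfies*
$$
U_i(x)\le\theta\,2^i\quad\text{for }j\le i\le k,\qquad U_j(x)\le\theta e^{-\Lambda}2^j .\tag{4.1}
$$
*Then $\omega(E)\lesssim\theta\,2^k/\Lambda$.*

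*Proof.* We may assume that $\omega(E)>0$. Put $s=2^j$ and $R=2^k$, and fix $x_0\in E$.

**Step 1. Smoothing.** Consider the $1$-Lipschitz function
$$
d(y):=\max\big(s,\operatorname{dist}(y,E)\big).
$$
For $a\in A$, put $\varphi_a(y)=d(a)^{-2}\varphi\big((y-a)/d(a)\big)$, and let $w_a$ be the potential of $\varphi_a$. By Newton's theorem,
$$
w_a(y)=\frac1{2\pi}\log|y-a|\quad\text{if }|y-a|\ge\frac{d(a)}2 .
$$
Moreover, for all $y$,
$$
|\nabla w_a(y)|\lesssim\frac1{\max(|y-a|,d(a))}\le\frac2{d(y)}.\tag{4.2}
$$
Define the smooth subharmonic function $w:=\sum_{a\in A}\omega(a)w_a$. We claim that
$$
|\nabla w|\lesssim\theta\ \ \text{on }B(x_0,4R),\qquad|\nabla w|\lesssim\theta e^{-\Lambda}\ \ \text{on }\{\operatorname{dist}(\cdot,E)\le s/2\}.\tag{4.3}
$$

Let $y\in B(x_0,4R)$, and let $x$ be a point of $E$ nearest to $y$. Take the largest $i\in\{j,\dots,k\}$ for which $r:=2^i\le d(y)$. Then $|y-x|\le d(y)\le4r$.

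If $|a-x|>16r$, then $d(a)\le|a-x|$ and $|y-a|\ge\frac34|a-x|$. Hence $w_a=\frac1{2\pi}\log|\cdot-a|$ near $y$. By Lemma 3.2.(1), these points contribute $O(U_i(x)/r)$ to $\nabla w(y)$. By (4.2), the other points contribute $O(M_i(x)/r)$. Therefore
$$
|\nabla w(y)|\lesssim U_i(x)/2^i .
$$
If $\operatorname{dist}(y,E)\le s/2$, then $y\in B(x_0,4R)$ and $i=j$. So (4.3) follows from (4.1).

**Step 2. Localization.** Take $\chi\in C_c^\infty(\mathbb R^2)$, supported in $B(x_0,4R)$, such that
$$
0\le\chi\le1,\qquad\chi=1\ \text{on }B(x_0,2R),\qquad R|\nabla\chi|+R^2|D^2\chi|\lesssim1 .
$$
Put $v_0=\chi\cdot(w-w(x_0))$. By (4.3), $|\nabla v_0|\lesssim\theta$. Since $\Delta w\ge0$, there is an absolute constant $C_1$ such that
$$
\Delta v_0\ge-\frac{C_1\theta}R\,1_{\{2R\le|y-x_0|\le4R\}}.
$$

Choose a smooth function $b$, radial about $x_0$, with $0\le b\le C_1\theta/R$. We require that $b=C_1\theta/R$ on the annulus above and that $b$ is supported in $\{3R/2<|y-x_0|<5R\}$. Its potential $v_1$ satisfies $|\nabla v_1|\lesssim\theta$ everywhere, and $\nabla v_1=0$ on $B(x_0,3R/2)$.

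The function $f:=\Delta v_0+b$ is smooth, nonnegative, and supported in $B(x_0,5R)$. Since $v_0$ has compact support, the potential of $f$ is $v=v_0+v_1$. On $B(x_0,3R/2)$ we have
$$
\nabla v=\nabla w,\qquad f=\Delta w\ge\sum_{a\in E}\omega(a)\varphi_a .
$$

**Step 3. Conclusion.** For $a\in E$, the function $\varphi_a$ is supported in $B(a,s/2)\subset B(x_0,3R/2)$. By (4.3), we can therefore choose $\Theta=C\theta$ so that $|\nabla v|\le\Theta$ everywhere and
$$
\int_{\{|\nabla v|\le\Theta e^{-\Lambda}\}}f\,dy\ge\omega(E).
$$
Corollary 2.2 completes the proof. ∎

### 4.2. Proof of the moment estimate

For $x\in A$ and $0<\delta\le1/8$, we denote
$$
S_k(x):=\log\frac{U_k(x)}{2^k},\qquad Z_k:=\sum_{x\in A}\omega(x)e^{-\delta S_k(x)}.
$$
Let $N$ be the integer with $n\le2^N<2n$.

**Lemma 4.2.** *There is an absolute constant $C_2\ge1$ such that for $0\le j\le N$,*
$$
Z_j\le C_2Z_N+C_2\,\delta^2\sum_{k=j+1}^NZ_k .
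$$

We first show how this lemma gives the main theorem, and then prove the lemma.

*Proof of Theorem 1.1.* Let $Y_j$ be the right-hand side in Lemma 4.2. Then
$$
Y_{j-1}=Y_j+C_2\delta^2Z_j\le(1+C_2\delta^2)Y_j ,
$$
and so $Z_0\le C_2e^{C_2\delta^2N}Z_N$. On $A$ we have $U_N\ge M_N\ge1/8$, which gives $Z_N\le(16n)^\delta$. Since $U_0=M_0$, we conclude that
$$
\sum_{x\in A}\omega(x)M_0(x)^{-\delta}\le Cn^{\delta+C\delta^2}\qquad\text{for }0<\delta\le1/8 .\tag{4.4}
$$

Let $\delta\le1/16$. By the Cauchy–Schwarz and Jensen inequalities,
$$
\sum\omega^{1-\delta}\le\Big(\sum\omega M_0^{-2\delta}\Big)^{1/2}\Big(\sum\omega\,(M_0/\omega)^{2\delta}\Big)^{1/2}\le\Big(\sum\omega M_0^{-2\delta}\Big)^{1/2}\Big(\sum M_0\Big)^{\delta}.
$$
Now (1.1) follows from (4.4), applied with $2\delta$, and Lemma 3.1.(3).

If $1/16<\delta<1$, Hölder's inequality gives
$$
\sum\omega^{1-\delta}\le(\#A)^\delta\lesssim n^{2\delta}\le n^{\delta+16\delta^2}.
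$$
This completes the proof. ∎

*Proof of Lemma 4.2.* Fix $j<N$, the case $j=N$ being trivial, and put $T=1/\delta\ge8$. We call $k\in\{j+1,\dots,N\}$ a *record* for $x\in A$ if
$$
S_k(x)>S_i(x)\quad\text{for all }j\le i<k .
$$
Let $E_k$ be the set of all $x\in A$ for which $k$ is a record and $S_k(x)>S_j(x)+T$.

**Step 1.** We claim that for every $x\in A$,
$$
e^{-\delta S_j(x)}\le e^2e^{-\delta S_N(x)}+4e^2\delta\sum_{k=j+1}^N1_{E_k}(x)\,e^{-\delta S_k(x)}.\tag{4.5}
$$
This is clear if $S_N(x)\le S_j(x)+2T$, so assume the contrary. By Lemma 3.1.(1),
$$
S_{k+1}-S_k\le\log(9/2)<2 .
$$
For $l=0,\dots,\lfloor T/2\rfloor-1$, let $k_l$ be the first index $k>j$ with $S_k(x)>S_j(x)+T+2l$. Then $k_l\le N$, the index $k_l$ is a record, and
$$
T+2l<S_{k_l}(x)-S_j(x)<T+2l+2\le2T .
$$
In particular, the indices $k_l$ are distinct. For each of them, $x\in E_{k_l}$ and $e^{-\delta S_j(x)}\le e^2e^{-\delta S_{k_l}(x)}$. Their number is at least $T/4$, so averaging over $l$ gives (4.5).

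**Step 2.** It remains to prove that for each $k$,
$$
\sum_{x\in E_k}\omega(x)e^{-\delta S_k(x)}\lesssim\delta Z_k .\tag{4.6}
$$
Indeed, multiplying (4.5) by $\omega(x)$, summing over $x$, and using (4.6) proves the lemma.

Put $r=2^k$, and partition the plane into squares $Q$ of side $r/2$. For each $Q$ that meets $E_k$, choose a point $x_Q\in E_k\cap Q$ at which $U_k$ is largest on $E_k\cap Q$.

By the definition of $E_k$, the set $E_k\cap Q$ satisfies (4.1) with $\theta=U_k(x_Q)/r$ and $\Lambda=T$. Moreover, $k$ is a record for $x_Q$, so $U_k(x_Q)>2U_{k-1}(x_Q)$. Since $U_k=U_{k-1}+M_k$, this means that $U_k(x_Q)<2M_k(x_Q)$. Proposition 4.1 therefore yields
$$
\omega(E_k\cap Q)\lesssim\delta\,M_k(x_Q).\tag{4.7}
$$

Applying Lemma 3.2.(2) twice, we see that for $x\in A\cap Q$ and any $a\in A$,
$$
e^{-\delta S_k(x)}\lesssim e^{-\delta S_k(x_Q)}\lesssim\Big(1+\frac{|x_Q-a|}r\Big)^{4\delta}e^{-\delta S_k(a)} .
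$$
Combining this with (4.7) and the definition of $M_k$, we obtain
$$
\sum_{x\in E_k}\omega(x)e^{-\delta S_k(x)}\lesssim\delta\sum_{a\in A}\omega(a)e^{-\delta S_k(a)}\sum_Q\Big(1+\frac{|x_Q-a|}r\Big)^{-3+4\delta}.
$$
The inner sum is bounded by an absolute constant, because $3-4\delta\ge5/2$. This proves (4.6). ∎

### 4.3. Proof of the entropy estimate

*Proof of Theorem 1.2.* Let $v$ be the potential of $f:=\sum_{a\in A}\omega(a)\varphi(\cdot-a)$. Fix $x\in A$ and $y\in B(x,1/2)$.

By Newton's theorem and Lemma 3.2.(1) with $k=0$, the points with $|a-x|>16$ contribute $O(M_0(x))$ to $\nabla v(y)$. The other points have total mass $O(M_0(x))$, and the potential of $\varphi$ has bounded gradient. Hence $|\nabla v|\lesssim M_0(x)$ on $B(x,1/2)$, and so
$$
\sum_{x\in A}\omega(x)\log M_0(x)\ge\int f\log|\nabla v|\,dy-C .
$$

By (3.1), the potential of $\varphi$ differs from $\mathfrak a$ by a bounded function on $\mathbb Z^2$. Thus (3.2) gives $\min v\le v(x)\le\gamma(A)+C$ for $x\in A$. Theorem 2.1 with $m=1$ now implies
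$$
\sum_{x\in A}\omega(x)\log M_0(x)\ge-2\pi\gamma(A)-C .
$$
On the other hand, Jensen's inequality and Lemma 3.1.(3) give
$$
\sum_{x\in A}\omega(x)\log\frac{M_0(x)}{\omega(x)}\le\log\sum_{x\in A}M_0(x)\le C .
$$
Subtracting the former inequality from the latter proves the first assertion. The second was noted below (3.2). ∎

## 5. Application I – The size of the support

In this section, we convert (1.1) into bounds for the number of points that carry $\omega$.

**Corollary 5.1** (Discrete Jones–Wolff theorem).

1. *For $0\le\lambda\le\log n$,*
$$
\omega\big(\{x:\ \omega(x)<e^{-\lambda}/n\}\big)\le C_0\exp\Big(-\frac{\lambda^2}{4C_0\log n}\Big).
$$
2. *For every $\varepsilon\in(0,1)$, there is $A'\subset A$ such that*
$$
\omega(A')\ge1-\varepsilon\qquad\text{and}\qquad\#A'\le n\exp\Big(C\sqrt{\log n\,\log(2/\varepsilon)}\Big).
$$

*Proof.* (1) We may assume that $\lambda>0$. By (1.1), for every $\delta\in(0,1)$ the left-hand side is at most
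$$
(e^{-\lambda}/n)^\delta\sum\omega^{1-\delta}\le C_0\exp\big(-\delta\lambda+C_0\delta^2\log n\big).
$$
Take $\delta=\lambda/(2C_0\log n)$.

(2) Put $\lambda=\big(4C_0\log n\,\log(C_0/\varepsilon)\big)^{1/2}$. If $\lambda\le\log n$, take $A'=\{x:\omega(x)\ge e^{-\lambda}/n\}$. This set has at most $ne^\lambda$ points, and (1) bounds the mass of its complement by $\varepsilon$. If $\lambda>\log n$, take $A'=A$, which has $O(n^2)=O(ne^\lambda)$ points. ∎

**Corollary 5.2.** *For $1\le\beta\le2$,*
$$
\#\{x\in A:\ \omega(x)\ge n^{-\beta}\}\le C_0\,n^{\beta-(\beta-1)^2/(4C_0)}.
$$

*Proof.* The case $\beta=1$ is trivial. Otherwise, the left-hand side is at most $n^{\beta(1-\delta)}\sum\omega^{1-\delta}$. Apply (1.1) with $\delta=(\beta-1)/(2C_0)$. ∎

## 6. Application II – Arbitrary starting points

Because Theorem 1.1 holds for every set, it can be applied to pieces of $A$. This allows us to start the walk anywhere. We use the standard Harnack estimate (see [12, Theorem 2.1.3]): there is an absolute constant $C_3\ge1$ such that for every finite nonempty $F\subset\mathbb Z^2$,
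$$
H_F(z,\cdot)\le C_3\,\omega_F\quad\text{whenever}\quad\operatorname{dist}(z,F)\ge C_3\operatorname{diam}F .\tag{6.1}
$$

**Theorem 6.1.** *For every $z\in\mathbb Z^2$ and $\delta\in(0,1)$,*
$$
\sum_{x\in A}H_A(z,x)^{1-\delta}\le\frac C\delta\,n^{\delta+C_0\delta^2}.
$$

**Corollary 6.2.** *For every $z\in\mathbb Z^2$ and $\varepsilon\in(0,1)$, there is $A'\subset A$ with $\#A'\le n^{1+\varepsilon}$ such that*
$$
\mathbb P_z(X_{\tau_A}\notin A')\le\frac C\varepsilon\,n^{-\varepsilon^2/(4C_0)}.
$$

*Proof of Corollary 6.2.* Take $A'=\{x:H_A(z,x)\ge n^{-1-\varepsilon}\}$. The probability in question is at most $n^{-\delta(1+\varepsilon)}\sum_xH_A(z,x)^{1-\delta}$. Apply Theorem 6.1 with $\delta=\varepsilon/(2C_0)$. ∎

*Proof of Theorem 6.1.* We may assume that $z\notin A$. Put $\sigma=\delta+C_0\delta^2$, and for $i\ge0$ let
$$
A_i=\{x\in A:\ 2^i\le|x-z|<2^{i+1}\}.
$$
Each $A_i$ is a union of at most $C$ sets $F$ of diameter at most $2^i/C_3$. For $x\in F$, the inclusion $F\subset A$ and (6.1) give
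$$
H_A(z,x)\le H_F(z,x)\le C_3\,\omega_F(x).
$$
Applying Theorem 1.1 to each $F$, we obtain
$$
\sum_{x\in A_i}H_A(z,x)^{1-\delta}\lesssim\min(2^i,n)^\sigma .
$$
The indices with $2^i\le n$ contribute $O(n^\sigma/\delta)$ in total. Since $\operatorname{diam}A\le n$, at most two of the sets $A_i$ with $2^i>n$ are nonempty. This completes the proof. ∎
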